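\documentclass[a4paper,oneside,11pt]{amsart}

\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\Ein}{\mathbf{Ein}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cell}{\mathcal{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fl}{\mathfrak{l}}
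\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Rk}{Rk}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Parabolic geometries with lattice actions]{Closed parabolic geometries with a lattice action of maximal real-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a semisimple Lie group $G$, acting with finite kernel and discrete image on a closed regular parabolic geometry $M$ modeled on a flag manifold $H/P$. We show that $\Rk_\R G \leq \Rk_\R H$, and that in case of equality $M$ is a quotient of the universal cover of $H/P$. The lattice need not be uniform or irreducible. When $G$ is simple of higher rank, it is enough to assume that the action is unbounded. We deduce the list of closed pseudo-Riemannian manifolds with an unbounded conformal action of such a lattice of maximal real-rank, in every signature. In Lorentzian signature, this determines all closed manifolds with an unbounded conformal action of a lattice in a higher-rank simple Lie group with finite center.
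\end{abstract}

\maketitle

\section{Introduction}

A guiding idea of Zimmer's program is that a lattice should not act on a closed manifold in many more ways than its ambient Lie group does. This article establishes that idea, in maximal real-rank, for actions on \textit{parabolic geometries}. These are the Cartan geometries modeled on a flag manifold $\X = H/P$, and they include conformal, projective and non-degenerate CR structures (\cite{CS}).

For connected groups the answer is known. After the conformal case was treated by Bader--Nevo \cite{BN} and Frances--Zeghib \cite{FZ}, Bader, Frances and Melnick \cite[Theorems 1.3 and 1.5]{BFM} proved that a connected group of automorphisms of a closed regular parabolic geometry has real-rank at most $\Rk_\R H$, and that equality forces the manifold to be a quotient of the universal cover $\tilde{\X}$. Their method uses the Lie algebra of the acting group and, as they point out, gives no information on discrete groups.

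For a \textit{uniform} lattice in a higher-rank \textit{simple} Lie group, Pecastaing \cite{Pec1} obtained the rank bound and flatness in maximal rank for conformal structures, building on \cite{BFH,BRW1}. In \cite{Pec2} he obtained the global conclusion for projective structures and for conformal structures of signature $(p,q)$ with $\min(p,q) \geq 2$, and he left the Lorentzian case open. Ongoing work with Barbot on that case was announced in \cite{Pec3}; we do not know of a written account. The projective result has since been superseded: Brown, Rodriguez Hertz and Wang \cite{BRW2} classified the smooth actions of all lattices of $\SL(n+1,\R)$ on closed $n$-manifolds, and more generally, for many groups $G$, the actions in the dimension of the smallest flag manifold of $G$. In our setting the dimension of the manifold is not bounded in terms of $G$. For instance, $\SO(2,3)$ acts conformally on closed Lorentzian manifolds of every dimension $n\geq 3$.

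\subsection{Main results}

We say that a homomorphism from a discrete group to a Lie group is \textit{proper} if it has finite kernel and discrete image, and \textit{unbounded} if its image is not relatively compact. Our conventions on parabolic geometries are given in Section \ref{s:prelim}.

\begin{theorem}
\label{thm:main}
Let $G$ be a connected semisimple Lie group with finite center and no compact factor, and let $\Gamma<G$ be any lattice. Let $M$ be a closed manifold with a regular parabolic geometry modeled on $\X=H/P$, and let $\rho : \Gamma \to \Aut(M)$ be proper. Then $\Rk_\R G \leq \Rk_\R H$. If equality holds, then $M$ is isomorphic to $\Lambda \backslash \tilde{\X}$, where $\Lambda$ is a group of automorphisms of $\tilde{\X}$ acting freely and properly.

If $G$ is simple and $\Rk_\R G \geq 2$, the same holds as soon as $\rho$ is unbounded.
\end{theorem}

For irreducible lattices, the action can be described as well. We denote by $\varpi : \tilde{G} \to G$ the universal cover.

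\begin{theorem}
\label{thm:extension}
In the equality case of Theorem \ref{thm:main}, assume that $\Gamma$ is irreducible, that $\Rk_\R G \geq 2$ and that $\h$ is simple. Then there is an embedding $\g \subset \h$ such that $\Lambda$ centralizes $\g$, so that the action of $\tilde{G}$ on $\tilde{\X}$ descends to $\bar\rho : \tilde{G} \to \Aut(M)$, and the following hold.
\begin{enumerate}
\item The centralizer $K$ of $\bar\rho(\tilde{G})$ in $\Aut(M)$ is compact.
\item There are a finite index subgroup $\Gamma'<\Gamma$ and a homomorphism $\rho_K : \varpi^{-1}(\Gamma') \to K$ such that $\rho(\varpi(\gamma)) = \bar\rho(\gamma)\rho_K(\gamma)$ for all $\gamma \in \varpi^{-1}(\Gamma')$.
\item If $G$ is simple, then $\bar\rho$ factors through a finite cover of $G$.
\end{enumerate}
\end{theorem}

In conformal geometry this leads to an explicit list. Below, $\Sph^p \times \Sph^q$ and $\R \times \Sph^{n-1}$ carry the conformal classes of $-g_{\Sph^p} \oplus g_{\Sph^q}$ and $-dt^2 \oplus g_{\Sph^{n-1}}$.

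\begin{theorem}
\label{thm:conformal}
Let $(M,g)$ be a closed pseudo-Riemannian manifold of signature $(p,q)$, with $1 \leq p \leq q$ and $n=p+q \geq 3$. Let $\Gamma$ be any lattice in a connected simple Lie group $G$ with finite center and real-rank at least $2$, and let $\rho : \Gamma \to \Conf(M,g)$ be unbounded. Then $\Rk_\R G \leq p+1$. If equality holds, which is automatic for $p=1$, then $\g \simeq \so(p+1,k)$ with $\max(p+1,3) \leq k \leq q+1$, and $(M,g)$ is conformally equivalent to one of the following.
\begin{enumerate}
\item If $p \geq 2$: the product $\Sph^p \times \Sph^q$, or its quotient by one of the involutions
\[
\iota_l(x,y) = (-x,\,-y_1,\ldots,-y_l,\,y_{l+1},\ldots,y_{q+1}), \qquad k \leq l \leq q+1 .
\]
\item If $p=1$: the quotient of $\R \times \Sph^{n-1}$ by the group generated by
\[
(t,y) \mapsto (t+j\pi,\,(-1)^j\sigma y),
\]
where $j \geq 1$ is an integer and $\sigma \in O(n)$ has finite order and fixes $\R^k$ pointwise.
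\end{enumerate}
Conversely, on each of these manifolds, all lattices of some finite cover of $\SO_0(p+1,k)$ have an unbounded conformal action.
\end{theorem}

\begin{remark}
The quotient by $\iota_{q+1}$ is the Einstein universe $\Ein^{p,q}$. For $l \leq q$, the involution $\iota_l$ is not central in $O(p+1,q+1)$, so the quotient is equivalent neither to $\Ein^{p,q}$ nor to its double cover. These manifolds have to be added to the statements of Theorems 2 and 3 in the arXiv version of \cite{Pec2}. What the argument given there shows is that $\tilde{M} \simeq \Sph^p \times \Sph^q$ and $|\pi_1(M)| \leq 2$.
\end{remark}

\begin{remark}
The conclusion of Theorem \ref{thm:main} fails if the rank is lowered by one. For $2 \leq p<q$, the lattice $\SO(p,q;\Z)$ acts properly and isometrically on the product of the flat torus $\R^{p,q}/\Z^{p+q}$ with a round $\Sph^2$, which is not conformally flat. Also, ``proper'' cannot be weakened to ``unbounded'' when $G$ is not simple. The irreducible lattice $\SL(2,\Z[\sqrt2])$ of $\SL(2,\R)^2$ acts isometrically and unboundedly, through the first factor, on the closed Lorentzian manifolds $\PSL(2,\R)/\Delta$, and these are not covered by $\R \times \Sph^2$.
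\end{remark}

\subsection{Structure of the proof: counting, then maximal charts}

From \cite{Pec2} we borrow the notion of \textit{maximal chart}, here an open subset of $M$ isomorphic to the open Bruhat cell of $\X$, and the plan of covering $M$ by such charts. Both halves of that plan are carried out by different means.

The dynamical half uses only one property of $\Gamma$: it carries a cocycle over an action of $\Z^r$, $r=\Rk_\R G$, whose values spread out exponentially fast in every direction (Definition \ref{def:spread}). Because $\Gamma$ acts properly on the Cartan bundle, only polynomially many of its elements can have a holonomy of a given size. Comparing the two estimates shows that the Lyapunov exponents define an \textit{injective} linear map from $\R^r$ to a Cartan subspace of $\h$. In maximal rank this map is onto, so that some direction is contracting and produces a maximal chart. Neither super-rigidity nor Pesin theory is needed. The idea of turning properness on the frame bundle into growth of derivatives comes from Gromov \cite{Gro} and Frances \cite{Fr2}, who use coarse embeddings. For uniform lattices, the rank inequality alone can also be derived along those lines from Bensaid's theorem \cite{Ben}.

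The geometric half is the following statement, proved in \cite{Pec2} for $\R P^n$ and for $\Ein^{p,q}$ with $\min(p,q) \geq 2$.

\begin{theorem}
\label{thm:complete}
Let $M$ be a closed manifold with a parabolic geometry modeled on any flag manifold $\X$. If $M$ is covered by maximal charts, then $M$ is isomorphic to a quotient $\Lambda \backslash \tilde{\X}$.
\end{theorem}

We do not study how the charts intersect. Instead, we follow the curves tangent to simple root spaces, which have at most one point outside any Bruhat cell that they meet. Compactness of $\tilde{\X}$ plays no role, so the Lorentzian case needs no special treatment.

\subsection*{Plan of the article}

Section \ref{s:prelim} contains the background and a lemma on Bruhat cells. In Section \ref{s:spread} we construct spread cocycles in lattices. Section \ref{s:atlas} gives the rank bound and the atlas of maximal charts. Theorem \ref{thm:complete}, and Theorem \ref{thm:main} for proper actions, are proved in Section \ref{s:complete}. Section \ref{s:extension} deals with unbounded actions and Theorem \ref{thm:extension}, and Section \ref{s:conformal} with Theorem \ref{thm:conformal}.

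\subsection*{Convention and notations}

The manifold $M$ is smooth, closed and connected. The group $G$ is always as in Theorem \ref{thm:main}. The identity component of a Lie group $L$ is written $L^\circ$, and its Lie algebra $\fl$.

\section{Flag manifolds and parabolic geometries}
\label{s:prelim}

\subsection{The model space}

Let $\h$ be a real semisimple Lie algebra of dimension $d$, and $\p$ a parabolic subalgebra containing no non-zero ideal of $\h$. Let $H$ be an open subgroup of $\Aut(\h)$ and $P$ the normalizer of $\p$ in $H$. We assume that $\X = H/P$ is connected. Elements of $H$ are viewed as linear maps of $\h$.

We fix a Cartan subspace $\fa \subset \p$, with restricted root spaces $\h_\lambda$, and a system of positive roots such that $\p \supset \h_0 \oplus \fu$, where $\fu = \bigoplus_{\lambda>0} \h_\lambda$. We put $A = \exp \fa$, $U = \exp \fu$ and $R = AU$. The group $R$ is contractible, and it is closed and cocompact in $P$.

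Let $E \in \fa$ be the grading element. It lies in the closed positive Weyl chamber, and $\p$ is the sum of the eigenspaces of $\ad E$ with non-negative eigenvalue. Let $\n_-$ be the sum of the other eigenspaces, $N_- = \exp \n_-$, and $P_0$ the centralizer of $E$ in $H$. The group $P_0$ normalizes $N_-$ and meets every component of $P$, so that $H = P_0H^\circ$. The set $\cell = N_-P$ is open in $H$ and diffeomorphic to $N_- \times P$, and $\cell/P$ is the open Bruhat cell of $\X$. We refer to \cite[Chapter 3]{CS} for these facts.

\begin{lemma}
\label{lem:panel}
Let $\alpha$ be a simple root, $Y \in \h_{-\alpha} \setminus \{0\}$ and $h \in H$. If the set $\{t \in \R : he^{tY} \in \cell\}$ is non-empty, then its complement in $\R$ has at most one element.
\end{lemma}

\begin{proof}
Since $P_0\cell = \cell$, we may assume $h \in H^\circ$. Let $Q$ be the minimal parabolic subgroup of $H^\circ$ with Lie algebra $\h_0 \oplus \fu$, and $Q^-$ the opposite one. We have $Q \subset P$ and $Q^- \subset N_-P_0$. Hence $\cell' = (\cell \cap H^\circ)/Q$ is an open, $Q^-$-invariant subset of $H^\circ/Q$.

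Let $s_\alpha$ be the reflection associated with $\alpha$, and consider the parabolic subgroup $Q_\alpha = Q \cup Qs_\alpha Q$. Then $Q_\alpha/Q$ is the union of the point $s_\alpha Q$ and of the dense subset $U_{-\alpha}Q/Q$, where $U_{-\alpha} = \exp(\h_{-\alpha} \oplus \h_{-2\alpha})$. By the Bruhat decomposition, $hQ_\alpha = q^-wQ_\alpha$ for some $q^- \in Q^-$ and some $w$ in the Weyl group. Replacing $w$ by $ws_\alpha$ if necessary, we have $w\alpha>0$, and then $wU_{-\alpha}w^{-1} \subset Q^-$. So all points of $hQ_\alpha/Q$ but one lie in a single $Q^-$-orbit, and they are dense in $hQ_\alpha/Q$. If $\cell'$ meets $hQ_\alpha/Q$, it therefore contains all these points. It remains to note that $t \mapsto he^{tY}Q$ is an injective map into $hQ_\alpha/Q$.
\end{proof}

\subsection{Parabolic geometries}

A parabolic geometry on $M$ modeled on $\X$ is a principal $P$-bundle $\pi : B \to M$ with a Cartan connection $\omega \in \Omega^1(B,\h)$. Thus $\omega$ is an isomorphism on each tangent space, it reproduces the generators of the fundamental vector fields, and the right action of $p \in P$ pulls it back to $p^{-1}\omega$. The model is $H \to \X$ with the Maurer--Cartan form $\omega_H$. The group $\Aut(M)$ of bundle automorphisms preserving $\omega$ is a Lie group, acting freely and properly on $B$ (see \cite[I.3]{Kob}).

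For $Y \in \h$, let $\exp(b,Y)$ be the image of $b$ by the time-one map of the vector field $\omega^{-1}(Y)$, when it exists. For $\gamma \in \Aut(M)$ and $p \in P$,
\begin{equation}
\label{eq:exp}
\gamma b = b'p \quad \Longrightarrow \quad \gamma \exp(b,Y) = \exp(b',pY)\,p ,
\end{equation}
and either side is defined as soon as the other one is.

The curvature is an $\Aut(M)$-invariant map $\kappa : B \to \K := \Hom(\Lambda^2(\h/\p),\h)$ satisfying $\kappa(bp) = p^{-1}\kappa(b)$. It vanishes exactly where $d\omega + \frac12[\omega,\omega]=0$. Let $\K_+ \subset \K$ be the sum of the eigenspaces of $E$ with positive eigenvalue. The geometry is \textit{regular} if $\kappa(B) \subset \K_+$. This is the standard condition, also assumed in \cite{BFM}, and it holds for the canonical Cartan connection of every classical parabolic structure. For conformal structures ($H = \PO(p+1,q+1)$) and projective structures ($H=\PGL(n+1,\R)$), one even has $\K_+ = \K$.

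\begin{definition}
An open set $O \subset M$ is a \textbf{maximal chart} if there is a $P$-equivariant diffeomorphism $\psi : \cell \to \pi^{-1}(O)$ such that $\psi^*\omega = \omega_H$.
\end{definition}

\section{Spread cocycles}
\label{s:spread}

We write $|\nu|$ for the supremum norm of $\nu \in \R^r$.

\begin{definition}
\label{def:spread}
Let $\Gamma$ be a countable group. A \textbf{spread cocycle of rank $r \geq 1$} in $\Gamma$ consists of an ergodic, measure-preserving action of $\Z^r$ on a standard probability space $(\Omega,m)$ and of a measurable map $\beta : \Z^r \times \Omega \to \Gamma$, with $\beta(\nu+\nu',x) = \beta(\nu,\nu'.x)\beta(\nu',x)$, such that:
\begin{enumerate}
\item[(S1)] $\beta$ takes values in a finitely generated subgroup, and for every $\nu$ the word length of $\beta(\nu,\cdot)$ in this subgroup is integrable;
\item[(S2)] there is $\eta>0$ such that, for every $\nu \neq 0$ and every sequence of subsets $F_k \subset \Gamma$ with $\# F_k \leq e^{\eta k|\nu|}$ for large $k$, we have $m\{x : \beta(k\nu,x) \in F_k\} \to 0$.
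\end{enumerate}
\end{definition}

The image of a spread cocycle under a homomorphism with finite kernel is a spread cocycle, with a smaller $\eta$. If $\Gamma_1$ and $\Gamma_2$ carry spread cocycles of ranks $r_1$ and $r_2$, then the product cocycle in $\Gamma_1 \times \Gamma_2$ is spread of rank $r_1+r_2$. Indeed, the product action of $\Z^{r_1} \times \Z^{r_2}$ is ergodic, and (S2) for $\nu = (\nu_1,\nu_2)$ follows by projecting $F_k$ to a factor $\Gamma_i$ such that $|\nu_i| = |\nu|$.

\begin{lemma}
\label{lem:free}
If $\gamma_1,\gamma_2 \in \Gamma$ generate a free semigroup, then $\Gamma$ carries a spread cocycle of rank $1$.
\end{lemma}

\begin{proof}
Take the shift on $\{\gamma_1,\gamma_2\}^\Z$ with the uniform Bernoulli measure, and the cocycle defined by $\beta(1,x) = x_0$. Every value of $\beta(\pm k,\cdot)$ has probability $2^{-k}$, so that any $\eta<\log 2$ works.
\end{proof}

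\begin{proposition}
\label{prop:spread}
Every lattice $\Gamma<G$ carries a spread cocycle of rank $r = \Rk_\R G$.
\end{proposition}

\begin{proof}
The group $G$ is an almost direct product of normal subgroups $G_i$ such that $\Gamma \cap G_i$ is an irreducible lattice of $G_i$ (\cite[Theorem 5.22]{Rag}). By the remarks above, we may assume $\Gamma$ irreducible. If $r=1$, then $\Gamma$ contains a non-abelian free group and Lemma \ref{lem:free} applies. So assume $r \geq 2$.

Given a Borel fundamental domain $\Omega \subset G$ for the right action of $\Gamma$, define $\beta(g,x) \in \Gamma$ by $gx \in \Omega\,\beta(g,x)$. This is a cocycle over the action $g.x = gx\beta(g,x)^{-1}$ of $G$ on $\Omega \simeq G/\Gamma$. Let $m$ be the Haar measure with $m(\Omega)=1$. The group $\Gamma$ is finitely generated, and $\Omega$ can be chosen so that the word length of $\beta(g,\cdot)$ is integrable for every $g$. This is clear for uniform lattices. For non-uniform ones it is a consequence of the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}, see \cite[\S 2]{Sha}. (It is stated there for linear groups. In general, choose $\Omega$ inside the preimage of such a domain for $\Ad \Gamma$.)

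Identify a Cartan subspace of $\g$ with $\R^r$ and restrict $\beta$ to $\exp(\Z^r)$. This group acts ergodically by Moore's theorem, and (S1) holds. There is $\eta>0$ such that every $\nu \in \R^r$ satisfies $\lambda(\nu) \geq 2\eta|\nu|$ for some restricted root $\lambda$ of $\g$. Fix $\nu \neq 0$, such a root, and a non-zero $Y \in \g_\lambda$. Put $g_k = \exp(k\nu)$ and $u_t = \exp(tY)$.

Let $K \subset G$ be compact and $\gamma \in \Gamma$, and let $D = K \cap g_k^{-1}K\gamma$. If $u_tD$ meets $D$, then $g_ku_tg_k^{-1} \in KK^{-1}$. Since $t \mapsto u_t$ is proper, this gives $|t| < \tau := Ce^{-2\eta k|\nu|}$, with $C$ independent of $k$ and $\gamma$. The sets $u_{i\tau}D$, for integers $0 \leq i \leq 1/\tau$, are thus pairwise disjoint, and they lie in the compact set $\bigcup_{0 \leq t \leq 1} u_tK$. Therefore $m(D) \leq C'e^{-2\eta k|\nu|}$, again uniformly in $k$ and $\gamma$.

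If $x \in \Omega \cap K$, $g_k.x \in K$ and $\beta(g_k,x) = \gamma$, then $x \in D$. So, for $F_k$ as in (S2) and $k$ large,
\[
m\{x : \beta(g_k,x) \in F_k\} \leq 2\,m(\Omega \setminus K) + C'e^{-\eta k|\nu|}.
\]
We conclude by letting $k \to \infty$ and then letting $K$ exhaust $G$.
\end{proof}

\section{Atlas of maximal charts}
\label{s:atlas}

This section is devoted to the following result, in which no lattice appears.

\begin{proposition}
\label{prop:atlas}
Let $M$ be a closed parabolic geometry modeled on $H/P$, and let $\Gamma<\Aut(M)$ be a discrete subgroup carrying a spread cocycle $\beta$ of rank $r$. Then $r \leq \Rk_\R H$. If $r = \Rk_\R H$ and the geometry is regular, then $M$ is covered by maximal charts.
\end{proposition}

\subsection{Counting automorphisms}

The manifold $W = B/R$ is compact and fibers over $M$. As $R$ is contractible, the principal $R$-bundle $B \to W$ has a smooth section $s$. We define $c : \Gamma \times W \to R$ by
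\[
\gamma\, s(w) = s(\gamma w)\, c(\gamma,w).
\]
It satisfies $c(\gamma\gamma',w) = c(\gamma,\gamma'w)c(\gamma',w)$.

Fix a Euclidean structure on $\h$ for which the $\h_\lambda$ are pairwise orthogonal, and let $\|\cdot\|$ be the operator norm. For $g \in R$, put $\ell(g) = \max(\|g\|,\|g^{-1}\|)$. This function is submultiplicative. In a suitable orthonormal basis, $g = au$ is upper triangular with diagonal part $a \in A$, and $u \in U$ is unipotent. Hence
\begin{equation}
\label{eq:norms}
\ell(a) \leq \ell(g) \quad \text{and} \quad \ell(u) \leq \ell(g)^2 .
\end{equation}
We endow $\fa$ with the norm $|\xi|_\fa = \max_\lambda |\lambda(\xi)|$, the maximum being over all roots. Then $\ell(\exp \xi) = e^{|\xi|_\fa}$.

\begin{lemma}
\label{lem:count}
There are constants $C,D>0$ such that, for all $T \geq 1$, the set
\[
\Gamma(T) = \{\gamma \in \Gamma : \ell(c(\gamma,w)) \leq T \text{ for some } w \in W\}
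\]
has at most $CT^D$ elements.
\end{lemma}

\begin{proof}
The form $\omega$ transports the Lebesgue measure of $\h$ to a $\Gamma$-invariant measure $\vol$ on $B$. It is also $P$-invariant, because automorphisms of $\h$ have determinant $\pm1$. In the coordinates $(w,g) \mapsto s(w)g$, it is therefore the product of a finite measure on $W$ and a right Haar measure of $R$.

Let $R_T = \{g \in R : \ell(g) \leq T\}$. In the coordinates $(\log a,\log u)$, the right Haar measure has density $\det(a|_\fu)$, and $\log u$ is a polynomial in $u$. So (\ref{eq:norms}) gives constants $C_0,D_0$ such that $\vol(s(W)R_T) \leq C_0T^{D_0}$.

By compactness of $W$, there are $\delta>0$ and a compact set $K \subset B$ such that, for all $w$, the map $Y \mapsto \exp(s(w),Y)$ embeds the $\delta$-ball of $\h$ into $K$, with Jacobian at least $1/2$. Choose $T_0$ with $K \subset s(W)R_{T_0}$.

Let $\gamma \in \Gamma(T)$, and let $w$ be such that $g = c(\gamma,w) \in R_T$. For $Y \in \h$ of norm less than $\delta/T$, formula (\ref{eq:exp}) gives
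\[
\gamma\exp(s(w),Y) = \exp(s(\gamma w),gY)\,g \in KR_T .
\]
Thus $\vol(\gamma K \cap KR_T) \geq C_1^{-1}T^{-d}$ for some constant $C_1$. On the other hand, $\Gamma$ acts properly discontinuously on $B$, so that a point of $B$ belongs to at most $C_2 = \#\{\gamma \in \Gamma : \gamma K \cap K \neq \emptyset\}<\infty$ of the sets $\gamma K$. Summing over $\gamma \in \Gamma(T)$, we get
\[
\#\Gamma(T) \leq C_1C_2T^d\vol(KR_T) \leq C_0C_1C_2\,T^d(T_0T)^{D_0}. \qedhere
\]
\end{proof}

\subsection{The Lyapunov map}
\label{ss:lyapunov}

Let $M' \subset M$ be a non-empty, compact, $\Gamma$-invariant subset, and let $W' \subset W$ be its preimage. The group $\Z^r$ acts on $\Omega \times W'$ by $\nu.(x,w) = (\nu.x,\beta(\nu,x)w)$. The probability measures on $\Omega \times W'$ projecting to $m$ form a weak-$*$ compact convex subset of the dual of $L^1(\Omega,C^0(W'))$. By the Markov--Kakutani theorem, some of them are invariant. Let $\mu$ be an extreme point among the invariant ones. It is ergodic, because $m$ is.

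For $z = (x,w)$, write
\[
c(\beta(\nu,x),w) = a(\nu,z)\,u(\nu,z), \qquad a(\nu,z) \in A, \ u(\nu,z) \in U .
\]
By (S1), the compactness of $W$ and (\ref{eq:norms}), the functions $\log\ell(a(\nu,\cdot))$ and $\log\ell(u(\nu,\cdot))$ are $\mu$-integrable. Since $\log a$ is an additive cocycle, the map
\[
\chi(\nu) = \int \log a(\nu,z)\,d\mu(z) \in \fa
\]
is additive on $\Z^r$. It extends to a linear map $\chi : \R^r \to \fa$.

Given $\nu \in \Z^r$ and $z$, we abbreviate $z_k = (k\nu).z$, $a_k = a(k\nu,z)$ and $u_k = u(k\nu,z)$. For almost every $z$,
\begin{equation}
\label{eq:birkhoff}
\frac1k\log a_k \to \chi(\nu) \quad \text{and} \quad \frac1k\log\ell(u(\nu,z_k)) \to 0 .
\end{equation}
Indeed, Birkhoff's theorem shows that $f(z_k)/k \to 0$ almost everywhere for any integrable $f$, which gives the second limit. It also shows that $\frac1k\log a_k$ converges to a function with integral $\chi(\nu)$. This function is invariant under all of $\Z^r$, because
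\[
\log a(k\nu,\nu'.z) - \log a(k\nu,z) = \log a(\nu',z_k) - \log a(\nu',z) = o(k).
\]
So it is constant.

Finally, the cocycle identity gives, for $k,l \geq 0$,
\begin{equation}
\label{eq:unipotent}
u_{k+l} = a_k^{-1}\,u(l\nu,z_k)\,a_k\,u_k .
\end{equation}
In particular $u_k = v_{k-1} \cdots v_0$, where $v_i = a_i^{-1}u(\nu,z_i)a_i \in U$.

\begin{lemma}
\label{lem:injective}
The map $\chi : \R^r \to \fa$ is injective. In particular, $r \leq \Rk_\R H$.
\end{lemma}

\begin{proof}
Let $\nu \in \Z^r \setminus \{0\}$ and $\theta = |\chi(\nu)|_\fa$. By (\ref{eq:birkhoff}), for almost every $z$ we have $\ell(a_k) = e^{k\theta+o(k)}$ and $\max_{i<k}\ell(v_i) \leq e^{2k\theta+o(k)}$. The matrices $v_i^{\pm1}-1$ are strictly upper triangular, so any product of $d$ of them is zero. Expanding the products that define $u_k^{\pm1}$, we obtain
\[
\ell(u_k) \leq \Big(1+2k\max_{i<k}\ell(v_i)\Big)^{d-1}, \quad \text{whence} \quad \ell(a_ku_k) \leq e^{2dk\theta+o(k)} .
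\]
Let $\epsilon>0$ and $F_k = \Gamma(e^{k(2d\theta+\epsilon)})$. For almost every $z=(x,w)$, we have $\beta(k\nu,x) \in F_k$ for all large $k$. Hence $m\{x : \beta(k\nu,x) \in F_k\} \to 1$. By Lemma \ref{lem:count}, $\# F_k \leq Ce^{kD(2d\theta+\epsilon)}$, so that (S2) forces $D(2d\theta+\epsilon) \geq \eta|\nu|$. As $\epsilon$ is arbitrary,
\[
|\chi(\nu)|_\fa \geq \frac{\eta}{2dD}\,|\nu| .
\]
This inequality extends to $\mathbf{Q}^r$ by homogeneity, and to $\R^r$ by continuity.
\end{proof}

\subsection{Contracting sequences}

From now on, we assume that $r = \dim\fa$ and that the geometry is regular. The next lemma provides a holonomy sequence, in the sense of Frances \cite{Fr1}, lying in $A$.

\begin{lemma}
\label{lem:contracting}
There are $b \in \pi^{-1}(M')$ and sequences $\gamma_k \in \Gamma$, $a_k \in A$ and $b_k \in B$ such that $\gamma_kb = b_ka_k$, the sequence $(b_k)$ is relatively compact, $a_k|_{\n_-} \to 0$ and $a_k^{-1}|_{\K_+} \to 0$.
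\end{lemma}

\begin{proof}
Consider the set of $\xi \in \fa$ on which all positive roots and all weights of $\K_+$ are positive. It is an open cone. It is non-empty, because it contains the points of the open Weyl chamber that are close to $E$. By Lemma \ref{lem:injective}, $\chi$ is an isomorphism, so that this cone contains $\chi(\nu)$ for some $\nu \in \Z^r$. We use the notations of Section \ref{ss:lyapunov} for this $\nu$. By (\ref{eq:birkhoff}), for almost every $z$ we have $a_k|_{\n_-} \to 0$ and $a_k^{-1}|_{\K_+} \to 0$.

For $u \in U$, the block of $u-1$ that maps $\h_\lambda$ to $\h_{\lambda'}$ vanishes unless $\lambda'-\lambda$ is a non-zero sum of positive roots. Replacing $u$ by $a_k^{-1}ua_k$ multiplies this block by $e^{-(\lambda'-\lambda)(\log a_k)}$. So (\ref{eq:birkhoff}) shows that $\|v_k-1\|$ decays exponentially. Therefore $u_k$ converges to some $u_\infty(z) \in U$, for almost every $z$. Letting $l \to \infty$ in (\ref{eq:unipotent}), we get
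\[
a_k\,u_k\,u_\infty(z)^{-1} = u_\infty(z_k)^{-1}a_k .
\]
For $z=(x,w)$, put $b(z) = s(w)u_\infty(z)^{-1} \in \pi^{-1}(M')$ and $\gamma_k = \beta(k\nu,x)$. Then
\[
\gamma_k\,b(z) = s(\gamma_kw)\,a_ku_ku_\infty(z)^{-1} = b(z_k)\,a_k .
\]
Choose a compact set $K \subset B$ with $\mu\{z : b(z) \in K\}>0$. By Poincar\'e recurrence, there is a point $z$ satisfying all of the above and such that $b(z_k) \in K$ for infinitely many $k$. We take $b=b(z)$ and $b_k = b(z_k)$, and we pass to this subsequence.
\end{proof}

\subsection{Construction of a maximal chart}

\begin{lemma}
\label{lem:chart}
If $b$ is as in Lemma \ref{lem:contracting}, then $\pi(b)$ lies in a maximal chart.
\end{lemma}

\begin{proof}
As $(b_k)$ is relatively compact, there are a ball $V \subset \n_-$ centered at $0$ and a compact set $K \subset B$ with the following property. For all $k$, the map $Y \mapsto \exp(b_k,Y)$ is defined on $V$, takes values in $K$, and its composition with $\pi$ is an open embedding of $V$ into $M$.

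Any bounded subset of $\n_-$ is contained in $a_k^{-1}V$ for large $k$. By (\ref{eq:exp}), for $Y \in a_k^{-1}V$ we have
\[
f(Y) := \exp(b,Y) = \gamma_k^{-1}\exp(b_k,a_kY)\,a_k .
\]
So $f$ is defined on all of $\n_-$, and $\pi \circ f$ is an open embedding on each $a_k^{-1}V$. It follows that $\pi \circ f$ is a diffeomorphism from $\n_-$ onto an open set $O \ni \pi(b)$. Moreover, for fixed $Y$ and large $k$,
\[
\kappa(f(Y)) = a_k^{-1}\,\kappa(\exp(b_k,a_kY)) \in a_k^{-1}\kappa(K).
\]
By regularity, $\kappa(K)$ is a compact subset of $\K_+$. Letting $k \to \infty$, we get $\kappa(f(Y))=0$.

Thus $f^*\omega$ satisfies the Maurer--Cartan equation on the vector space $\n_-$, and there is a map $F : \n_- \to H$ with $F(0)=1$ and $F^*\omega_H = f^*\omega$. Since $\omega(\frac{d}{dt}f(tY)) = Y$, we have $F(Y) = e^Y$. The formula $\psi(e^Yp) = f(Y)p$ then defines a $P$-equivariant diffeomorphism $\cell \to \pi^{-1}(O)$. The Cartan connections $\psi^*\omega$ and $\omega_H$ have the same restriction to the section $N_-$ of $\cell \to \cell/P$, so they are equal.
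\end{proof}

\subsection{Conclusion}

The rank bound in Proposition \ref{prop:atlas} is Lemma \ref{lem:injective}, applied with $M'=M$. In the equality case, let $M'$ be the complement of the union of all maximal charts. It is compact and $\Gamma$-invariant. If it were non-empty, Lemmas \ref{lem:contracting} and \ref{lem:chart} would give a maximal chart meeting it, which is absurd. This proves Proposition \ref{prop:atlas}.

\section{Completeness}
\label{s:complete}

We now prove Theorem \ref{thm:complete}. Assume that the closed manifold $M$ is covered by maximal charts.

\begin{lemma}
\label{lem:complete}
If $\alpha$ is a simple root and $Y \in \h_{-\alpha}$, then the vector field $\omega^{-1}(Y)$ is complete.
\end{lemma}

\begin{proof}
Let $\varphi : I \to B$ be a maximal integral curve. Since $Y$ can be replaced by $-Y$, it is enough to rule out that $t_+ = \sup I$ is finite. Assume that it is. As $M$ is compact, there is an increasing sequence $t_k \to t_+$ in $I$ such that $\pi(\varphi(t_k))$ converges to a point $x$. Let $O \ni x$ be a maximal chart, with isomorphism $\psi : \cell \to \pi^{-1}(O)$. We may assume that $\pi(\varphi(t_k)) \in O$ for all $k \geq 1$.

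Define $h_k \in H$ by $\varphi(t_k) = \psi(h_ke^{t_kY})$, and let $I_k$ be the connected component of $t_k$ in $\{t : h_ke^{tY} \in \cell\}$. On $I_k$, the curve $t \mapsto \psi(h_ke^{tY})$ is an integral curve of $\omega^{-1}(Y)$. By maximality, $I_k \subset I$ and this curve coincides with $\varphi$ on $I_k$. In particular $I_k$ is bounded from above, and Lemma \ref{lem:panel} implies that $I_k = (-\infty,s_k)$ with $t_k<s_k \leq t_+$.

Every $I_k$ therefore contains $t_1$, and evaluating at $t_1$ shows that $h_k = h_1$. Hence $s_k$ does not depend on $k$, so it equals $t_+$. This means that $h_1e^{t_+Y} \notin \cell$. But $\psi$ induces a homeomorphism $\cell/P \to O$ sending $h_1e^{t_kY}P$ to $\pi(\varphi(t_k))$, and the latter converges in $O$. So the limit $h_1e^{t_+Y}P$ belongs to $\cell/P$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
The curvature vanishes, so that $Y \mapsto \omega^{-1}(Y)$ is a homomorphism of Lie algebras. The Lie algebra $\h$ is generated by $\p$ and the spaces $\h_{-\alpha}$, $\alpha$ simple, and the corresponding vector fields are complete. By a theorem of Palais \cite[Chapter IV]{Pal}, a finite dimensional Lie algebra of vector fields that is generated by complete vector fields consists of complete vector fields, and it integrates to an action of the associated simply connected Lie group.

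Let $\tilde{B} \to \tilde{M}$ be the pull-back of $B$ to the universal cover of $M$. The developing map $\tilde{M} \to \X$ is induced by a $P$-equivariant map $\tilde{B} \to H$ pulling $\omega_H$ back to $\omega$ (\cite[Chapter 5]{Sharpe}). The universal cover of $H^\circ$ acts on the right on $\tilde{B}$ and on $H$, locally freely and transitively on each component, and this map is equivariant. So it is a covering. Consequently the local diffeomorphism $\tilde{M} \to \X$ lifts paths, and it is a covering too. Hence $\tilde{M} \simeq \tilde{\X}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for proper $\rho$]
By Proposition \ref{prop:spread}, the discrete subgroup $\rho(\Gamma)$ of $\Aut(M)$ carries a spread cocycle of rank $\Rk_\R G$. Apply Proposition \ref{prop:atlas} and Theorem \ref{thm:complete}.
\end{proof}

\begin{remark}
By Lemma \ref{lem:free}, the same proof applies to any discrete subgroup of $\Aut(M)$ that is a direct product of $r$ groups, each containing a free semigroup on two generators. We get $r \leq \Rk_\R H$, and equality implies that $M$ is a quotient of $\tilde{\X}$.
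\end{remark}

\section{Extension of the action}
\label{s:extension}

In this section, $\Gamma$ is irreducible and $\Rk_\R G \geq 2$. We use the following theorems of Margulis (\cite[Chapter IX]{Mar}, see also \cite[Chapters 16 and 17]{Mor}). They also apply to the finite index subgroups of $\Gamma$.
\begin{enumerate}
\item[(M1)] Normal subgroups of $\Gamma$ are finite or of finite index, and $\Gamma$ has finite abelianization.
\item[(M2)] The image of a finite dimensional real representation of $\Gamma$ has semisimple Zariski closure.
\item[(M3)] A homomorphism from $\Gamma$ to a connected, non-compact, simple Lie group with trivial center, whose image is Zariski dense over $\R$, extends continuously to $G$.
\end{enumerate}

\subsection{Homomorphisms into Lie groups}

The next lemma is a standard consequence of these results. We give the proof because the target is not assumed to be linear.

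\begin{lemma}
\label{lem:super}
Let $L$ be a connected Lie group and $\rho : \Gamma \to L$ a homomorphism. There are a finite index subgroup $\Gamma'<\Gamma$ and a continuous homomorphism $\bar\rho : \tilde{G} \to L$ such that $\bar\rho(\gamma)^{-1}\rho(\varpi(\gamma))$ centralizes $\bar\rho(\tilde{G})$ for all $\gamma \in \varpi^{-1}(\Gamma')$. Moreover:
\begin{enumerate}
\item if $\bar\rho$ is trivial, then $\rho(\Gamma)$ is relatively compact;
\item $\bar\rho$ is locally injective if and only if $\rho$ is proper.
\end{enumerate}
\end{lemma}

\begin{proof}
By (M2), the Lie algebra of the Zariski closure of $\Ad\rho(\Gamma)$ is semisimple. So it lies in the derived algebra of the algebraic hull of $\ad\fl$, which equals $[\ad\fl,\ad\fl]$ by Chevalley's theorem. By Levi's theorem, it is of the form $\ad\fs$ for a semisimple subalgebra $\fs \subset \fl$. Let $S$ be the connected subgroup of $L$ with Lie algebra $\fs$, with its own Lie group topology. A finite index subgroup of $\Gamma$ is mapped into $S\,Z(L)$. Its commutator subgroup $\Gamma'$ is mapped into $S$, and it has finite index by (M1).

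Write $S/Z(S) = S_1 \times S_2$, where $S_2$ is compact and $S_1$ has no compact factor. The image of $\Gamma'$ in this group is Zariski dense. By (M3), applied to each simple factor of $S_1$, the homomorphism $\Gamma' \to S_1$ extends to $\phi : G \to S_1$, and $\phi$ is onto by Zariski density. Let $\bar\rho : \tilde{G} \to S$ integrate $d\phi : \g \to \fs_1 \subset \fs$. The element $\bar\rho(\gamma)^{-1}\rho(\varpi(\gamma))$ projects trivially to $S_1$. So it acts trivially on $\fs_1$ and centralizes $\bar\rho(\tilde{G})$.

If $\bar\rho$ is trivial, then $S_1$ is trivial and $S$ is compact, which proves (1). If $\bar\rho$ is locally injective, then $\phi$ has finite kernel. Since $\Ad\rho(\gamma)|_{\fs_1} = \Ad\phi(\gamma)$ for $\gamma \in \Gamma'$, it follows that $\rho$ is proper.

Conversely, assume that $\rho$ is proper. Then $\Delta = \rho(\Gamma')$ is discrete in $S$, and $S_1$ is non-trivial by (1). The closure of $\Delta Z(S)$ normalizes $\Delta$. So its identity component centralizes $\Delta$, and it is trivial by Zariski density. Hence $\Delta$ has discrete image in $S_1 \times S_2$, and $\phi(\Gamma')$ is discrete in $S_1$. If $\ker\phi$ had positive dimension, then $\Gamma'\ker\phi$ would be dense in $G$ by irreducibility, and $\phi(\Gamma')$ would be dense in $S_1$. So $\bar\rho$ is locally injective.
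\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Let $G$ be simple of real-rank at least $2$, and assume that $\rho : \Gamma \to \Aut(M)$ is not proper. We show that it is bounded. Let $L$ be the closure of $\rho(\Gamma)$. The normal subgroup $\Gamma_0 = \rho^{-1}(L^\circ)$ is infinite: either $L$ is discrete and $\ker\rho$ is infinite, or $\rho(\Gamma_0)$ is dense in $L^\circ \neq \{1\}$. By (M1), $\Gamma_0$ has finite index. Apply Lemma \ref{lem:super} to $\Gamma_0 \to L^\circ$. By (2), $\bar\rho$ is not locally injective, so it is trivial because $\g$ is simple. By (1), $\rho(\Gamma)$ is relatively compact.
\end{proof}

\subsection{Proof of Theorem \ref{thm:extension}}
\label{ss:extension}

By Theorem \ref{thm:main} and its proof, $\rho$ is proper and $M = \Lambda\backslash\tilde{\X}$. By Liouville's theorem for Cartan geometries (\cite[Section 1.5]{CS}), $\hat{H} := \Aut(\tilde{\X})$ is the group of all lifts of elements of $H$. Let $\pr : \hat{H} \to H$ be the projection, whose kernel is $\pi_1(\X)$. We have $\Aut(M) = N_{\hat{H}}(\Lambda)/\Lambda$. The Lie algebra of this group is the subalgebra $\fj \subset \h$ of vectors fixed by $\pr(\Lambda)$.

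\begin{lemma}
The group $\Aut(M)/\Aut(M)^\circ$ is virtually cyclic (possibly finite).
\end{lemma}

\begin{proof}
A maximal compact subgroup of $H^\circ$ acts transitively on $\X$, and its center has dimension at most $1$ because $\h$ is simple. So $\pi_1(\X)$ is virtually cyclic, and $\tilde{\X}$ is compact or has two ends. As $\Lambda$ acts properly and cocompactly on $\tilde{\X}$, it is virtually cyclic too.

Such a group has finitely many outer automorphisms. Indeed, if it is infinite, it has a characteristic subgroup $\Lambda_0 \simeq \Z$ of finite index, and the automorphisms that are trivial on $\Lambda_0$ and on $\Lambda/\Lambda_0$ are parametrized, modulo conjugation by $\Lambda_0$, by the finite group $H^1(\Lambda/\Lambda_0,\Lambda_0)$. Consequently, the centralizer $\hat{J}$ of $\Lambda$ in $\hat{H}$ projects onto a finite index subgroup of $\Aut(M)$.

The centralizer $J$ of $\pr(\Lambda)$ in $H$ is open in a real algebraic group, so it has finitely many components. Both $J$ and $\hat{J}$ have Lie algebra $\fj$, so $\pr(\hat{J}^\circ) = J^\circ$. Hence $\hat{J}^\circ(\hat{J} \cap \pi_1(\X))$ has finite index in $\hat{J}$, and $\hat{J}/\hat{J}^\circ$ is virtually cyclic.
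\end{proof}

By (M1), a finite index subgroup of $\Gamma$ is therefore mapped into $\Aut(M)^\circ$. Lemma \ref{lem:super} gives $\Gamma'$ and a locally injective $\bar\rho : \tilde{G} \to \Aut(M)^\circ$. Its differential is an embedding $\g \subset \fj \subset \h$. Thus $\Lambda$ centralizes $\g$, and $\bar\rho$ is induced by the action of $\tilde{G}$ on $\tilde{\X}$.

Let $C$ be the centralizer of $\g$ in $H$. We claim that it is compact. By the Karpelevich--Mostow theorem, some Cartan involution of $\h$ preserves $\g$, and hence also the Lie algebra $\mathfrak{c}$ of $C$. Let $\mathfrak{m}$ be its $(-1)$-eigenspace. As the real-ranks are equal, a maximal abelian subspace of $\g \cap \mathfrak{m}$ is maximal abelian in $\mathfrak{m}$. So it contains $\mathfrak{c} \cap \mathfrak{m}$. This space is then central in $\g$, hence zero. Since $C$ is closed and has finitely many components, the claim follows.

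The group $\hat{C} = \pr^{-1}(C)$ contains $\pi_1(\X)$ as a cocompact subgroup, so it acts properly on $\tilde{\X}$. It contains $\Lambda$, which acts cocompactly on $\tilde{\X}$. Therefore $\Lambda\backslash\hat{C}$ is compact, and so is its closed subset $K = (N_{\hat{H}}(\Lambda) \cap \hat{C})/\Lambda$. This proves (1). By Lemma \ref{lem:super}, $\rho_K(\gamma) = \bar\rho(\gamma)^{-1}\rho(\varpi(\gamma))$ belongs to $K$. It is a homomorphism because $K$ commutes with $\bar\rho(\tilde{G})$. This proves (2).

If $G$ is simple, then $\tilde{G}$ and its lattice $\varpi^{-1}(\Gamma')$ have Kazhdan's property (T) (\cite[Sections 1.7 and 3.5]{BHV}). So all finite index subgroups of $\varpi^{-1}(\Gamma')$ have finite abelianization. The closure $K_1$ of the image of $\rho_K$ thus has a semisimple identity component, and its center is finite. For $\gamma \in \ker\varpi$, the element $\bar\rho(\gamma) = \rho_K(\gamma)^{-1}$ is central in $K_1$. Hence $\bar\rho(\ker\varpi)$ is finite, which proves (3). \qed

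\section{Conformal structures}
\label{s:conformal}

We finally prove Theorem \ref{thm:conformal}. The conformal class of $M$ defines a regular parabolic geometry modeled on $\X = \Ein^{p,q}$, the space of isotropic lines of $\R^{p+1,q+1}$, and $\Aut(M) = \Conf(M,g)$. Here $H = \PO(p+1,q+1)$ has real-rank $r=p+1$, and $\h$ is simple. Theorem \ref{thm:main} gives the rank bound. In the equality case, Theorem \ref{thm:extension} gives an embedding $\g \subset \h$ and shows that $M = \Lambda\backslash\tilde{\X}$ with $\Lambda \subset \hat{C}$, in the notations of Section \ref{ss:extension}.

\subsection{The Lie algebra}

Up to conjugacy, $\fa$ is a Cartan subspace of $\g$. Write $\R^{r,q+1} = V_1 \oplus V_0$, where $V_1$ is the sum of the non-zero weight spaces of $\fa$, of signature $(r,r)$, and $V_0$ is positive definite. The roots of $\h$ are the $\pm e_i \pm e_j$, whose root spaces are lines generating $\so(V_1)$, and the $\pm e_i$ if $V_0 \neq 0$.

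The roots of $\g$ form an irreducible subsystem of rank $r$ in $B_r$. Such a subsystem is $B_r$ or $D_r$, so that $\g \supset \so(V_1)$. Decomposing
\[
\h = \so(V_1) \oplus (V_1 \otimes V_0) \oplus \so(V_0)
\]
under $\so(V_1)$, we see that $\g$ is the sum of $\so(V_1)$, of $V_1 \otimes V_0'$ for some subspace $V_0' \subset V_0$, and of a subalgebra of $\so(V_0)$ preserving $V_0'$. Then $\so(V_1 \oplus V_0')$ is an ideal of $\g$. As $\g$ is simple, it is a standard $\so(r,k)$, with $\max(r,3) \leq k \leq q+1$. Its centralizer in $O(r,q+1)$ is $\{\pm1\} \times O(q+1-k)$.

\subsection{Non-Lorentzian case}

If $p \geq 2$, then $\tilde{\X} = \Sph^p \times \Sph^q$ is the space of isotropic half-lines, $\hat{H} = O(r,q+1)$ and $\hat{C} = \{\pm1\} \times O(q+1-k)$. Every element of the second factor fixes the isotropic half-lines of $\R^{r,k}$. As $\Lambda$ acts freely, it embeds into the first factor. So $\Lambda$ is trivial, or generated by $(-1,\sigma)$ with $\sigma^2=1$. Diagonalizing $\sigma$, we obtain one of the $\iota_l$ with $l \geq k$.

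Conversely, $\iota_l$ has no fixed point and commutes with $\SO_0(r,k)$, which therefore acts on the quotient.

\subsection{Lorentzian case}

If $p=1$, then $q+1=n$ and $\tilde{\X} = \R \times \Sph^{n-1}$, the covering map being $(t,y) \mapsto [\cos t : \sin t : y]$. Its deck group is generated by $\zeta(t,y) = (t+\pi,-y)$. We have $\hat{C} = \langle\zeta\rangle \times O(n-k)$, where $O(n-k)$ acts on the last $n-k$ coordinates of $y$. As before, $O(n-k)$ has fixed points, so $\Lambda$ embeds into $\langle\zeta\rangle$. It is non-trivial because $M$ is compact. Hence it is generated by $\zeta^j\sigma$, with $j \geq 1$ and $\sigma \in O(n-k)$.

Translations in $t$ are generated by $\so(2) \subset \g$. So $\zeta^2$ is the image of a central element of $\tilde{G}$, and a non-trivial power of this element lies in $\ker\varpi$. By Theorem \ref{thm:extension}(3), $\zeta^2$ induces a transformation of finite order of $M$. This means that a non-trivial power of $\zeta$ is a power of $\zeta^j\sigma$, that is, $\sigma$ has finite order.

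Conversely, $\zeta^j\sigma$ generates a free, proper and cocompact action, which commutes with the universal cover of $\SO_0(2,k)$. If $\sigma$ has finite order, then a non-trivial power of $\zeta^2$ acts trivially on the quotient. So the action on the quotient factors through a finite cover of $\SO_0(2,k)$.

\subsection{Conclusion}

In both cases, we have obtained on each manifold of the list a locally faithful conformal action of a finite cover of $\SO_0(p+1,k)$. Its restriction to any lattice is unbounded, as one sees in the adjoint representation of $\Conf(M,g)$. This completes the proof of Theorem \ref{thm:conformal}. \qed

\end{document}
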